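\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\def\ra{\rightarrow}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\CH{\mathrm{CH}}
\def\End{\mathrm{End}}
\def\Sq{\mathrm{Sq}}
\def\van{\mathrm{van}}
\def\prim{\mathrm{prim}}
\def\wN{\widetilde{N}}
\def\wP{\widetilde{P}}
\def\wR{\widetilde{R}}
\def\wU{\widetilde{U}}

\title[On stable birational types]{On stable birational types of hypersurface sections and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

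\maketitle

\section{Introduction}

Voisin's specialization method \cite{V15}, in the hands of Schreieder \cite{Sch}, Hotchkiss \cite{Hot}, and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ}, has shown that very general hypersurfaces of degree at least four are not stably rational, in any positive dimension. Much less is known about when two rationally connected varieties are stably birational to each other. One would like to compare their Hodge structures. However, a Hodge structure carrying no holomorphic forms can be created by blowing up, so there is no formal reason for it to appear on every model. We show that the vanishing cohomology of a hypersurface section does appear on every model, under a positivity condition that depends on neither the ambient variety nor its dimension:

\begin{theo} \label{theo:main}
Let $V$ be a smooth projective complex variety of dimension $n+1$, with $n\ge 36$. Let $L$ be a very ample line bundle separating $8$-jets at some point of $V$, e.g., $L=H^{\otimes d}$ with $H$ very ample and $d\ge 8$. Let $X\in |L|$ be very general. Then the Hodge structure
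$$H^n(X,\bQ)_{\van}=\ker\left(H^n(X,\bQ)\ra H^{n+2}(V,\bQ)\right)$$
is a direct summand of $H^n(Y,\bQ)$, for every smooth projective variety $Y$ stably birational to $X$.
\end{theo}

This applies to Fano varieties of arbitrarily large index, such as sections of Grassmannians and other homogeneous spaces. Combining it with properties of period maps, we obtain:

\begin{theo} \label{theo:ci}
Let $X\subset \bP^{n+r}$ be a very general complete intersection of multidegree $(d_1,\ldots,d_r)$, with $n\ge 36$ and $d_r\ge 8$. Up to isomorphism, only finitely many smooth complete intersections of the same dimension and multidegree are stably birational to $X$.
\end{theo}

Shinder \cite{Shi} began the study of how stable birational types vary in families. The closest precedent for our results is due to Voisin \cite{V26}. She recovers the intermediate Jacobian, up to isogeny, from the stable birational type of a very general cubic or quartic threefold, or quartic or sextic double solid. Her results in higher dimension are conditional. They assume that the diagonal has no \emph{cohomological} decomposition and, from dimension five on, cases of the integral Hodge conjecture. The first assumption does not follow formally from \cite{Hot,BBPZ}, since a cohomological decomposition may exist when a Chow decomposition does not \cite{Ott}. We follow Voisin in studying correspondences supported over a divisor, and prove a parity statement that replaces both assumptions. The bounds $8$ and $36$ come from our construction and are unlikely to be sharp.

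The proof degenerates $X$ to a bundle of affine Pfister quadrics over a product involving many elliptic curves. Pfister quadrics entered rationality questions through \cite{CTO} and \cite{Sch}, and degenerations of open varieties were used by Lange and Schreieder \cite{LS}. The main new step is a version of Rost's degree formula in which the degree of a zero-cycle is replaced by the action of a correspondence on the cohomology of the base. It draws on Merkurjev's proof of the original formula by Steenrod operations \cite{Mer}, on Vishik's use of their vanishing on cycles of small codimension \cite{Vis}, and on a non-vanishing argument of Gabber \cite{CT}.

\section{Organization of the proof}
\label{sect:org}

We work over $\bC$, and cycles have integer coefficients. A cycle $\Gamma$ on a product of two smooth projective varieties acts on cohomology by
$$\Gamma^*y=p_{1*}([\Gamma]\cup p_2^*y).$$
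Let $U$ be smooth of pure dimension $n$. An $n$-cycle on $U\times U$ is \emph{vertical} if it is supported on $D\times U$, for a closed subset $D$ of dimension less than $n$.

\begin{theo} \label{theo:parity}
Let $X$ be as in Theorem~\ref{theo:main}. Every vertical cycle on $X\times X$ acts on $H^n(X,\bQ)_{\van}$ as multiplication by an even integer.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Compare \cite[\S 3]{V26}. Fix a birational map
$$\Phi:X\times \bP^i\dashrightarrow Y\times \bP^j.$$
Let $\Gamma$ be the correspondence from $X$ to $Y$ obtained by composing a constant section $X\ra X\times \bP^i$, the graph of $\Phi$, and the projection to $Y$. Define $\Gamma'$ similarly, using $\Phi^{-1}$. Both $\Gamma^*$ and $\Gamma'^*$ preserve cohomological degree.

These correspondences induce mutually inverse isomorphisms on $\CH_0$ over every extension of $\bC$ \cite[Ex.~16.1.11]{Ful}. Applying this to the generic point of $X$ gives
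$$\Gamma'\circ \Gamma=\Delta_X+N \quad \text{in } \CH_n(X\times X),$$
with $N$ vertical. By Theorem~\ref{theo:parity}, $\Gamma^*\Gamma'^*$ acts on the vanishing cohomology by an odd integer, so $\Gamma'^*$ is injective there. Its image is a direct summand, since polarizable Hodge structures are semisimple.
\end{proof}

A cycle and its transpose have adjoint actions, so Theorem~\ref{theo:parity} also gives:

\begin{coro}
Let $X$ be as in Theorem~\ref{theo:main} and $D\subsetneq X$ closed. No odd multiple of $\Delta_X$ is homologous to a cycle supported on $(D\times X)\cup (X\times D)$. In particular, $X$ has no integral cohomological decomposition of the diagonal.
\end{coro}

The proof of Theorem~\ref{theo:parity} has the following steps:
\begin{itemize}
\item Section~\ref{sect:spec} specializes a vertical cycle from $X$ to bundles of affine quadrics defined by equations of small degree;
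\item Sections~\ref{sect:pfister} and \ref{sect:degree} establish the degree formula;
\item Section~\ref{sect:model} uses it to prove the parity statement for one such bundle;
\item Section~\ref{sect:sections} checks that this bundle has equations of the required degree.
\end{itemize}
Theorem~\ref{theo:ci} is proved in Section~\ref{sect:ci}.

\section{Specialization of vertical cycles}
\label{sect:spec}

Let $U$ be smooth and quasi-projective of pure dimension $n\ge 1$, and $m$ an integer. We say that $U$ \emph{has multiplier $m$} if there is a vertical cycle $N$ on $U\times U$ such that
\begin{equation} \label{eq:mult}
N\cdot (\gamma\times \gamma')=m\,\Delta_U\cdot (\gamma\times \gamma')
\end{equation}
for all $\gamma,\gamma'\in H_n(U,\bQ)$. Given a morphism $\varphi:U\ra V$, we say that $U$ has multiplier $m$ \emph{relative to $V$} if such an $N$ exists with (\ref{eq:mult}) required only for $\gamma,\gamma'\in \ker \varphi_*$. The two notions agree when $\varphi$ is constant, and both pass to open subsets.

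Let $\cU\ra B$ be a smooth morphism of quasi-projective varieties, of relative dimension $n$. By the usual Hilbert scheme argument, the vertical cycles on the $U_b\times U_b$ are parametrized by countably many smooth irreducible varieties $S\ra B$. After stratifying, we may assume that each family of cycles is flat over $S$ and that $\cU\times_BS\ra S$ is topologically locally trivial.

\begin{lemm} \label{lemm:spec}
Suppose that $B$ is irreducible, and let $\varphi:\cU\ra V$ be a morphism. If the fibers over a dense open subset of $B$ have multiplier $m$ relative to $V$, then so does every fiber.
\end{lemm}

\begin{proof}
Over each $S$, the kernels of $\varphi_*$ form a local system and both sides of (\ref{eq:mult}) are locally constant. So the condition holds at all points of $S$ or at none. By countability, it holds on some $S$ dominating $B$.

Given $b\in B$, choose a smooth pointed curve $(B',0)\ra (B,b)$ such that $B'\setminus \{0\}$ lifts to $S$. Put $\cU'=\cU\times_BB'$, and let $\cN$ be the closure in $\cU'\times_{B'}\cU'$ of the resulting family of cycles. Consider the closure of its first projection. This has dimension at most $n$ and all its components dominate $B'$. Hence the special fiber $N_0$ of $\cN$ is vertical.

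Since $\cU'\ra B'$ is a submersion, compact cycles $\gamma,\gamma'$ on $U_b$ can be pushed into nearby fibers, without changing their images in $H_n(V,\bQ)$. The two sides of (\ref{eq:mult}) are the values on $\gamma\times \gamma'$ of cohomology classes on $\cU'\times_{B'}\cU'$, so they do not change either. Thus (\ref{eq:mult}) holds for $N_0$.
\end{proof}

\begin{lemm} \label{lemm:affine}
Let $V$ and $L$ be as in Theorem~\ref{theo:main}, and suppose that the general member of $|L|$ has multiplier $m$ relative to $V$. Then the smooth locus of every hypersurface of degree at most $8$ in $\bA^{n+1}$ has multiplier $m$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lemm:spec}, the smooth locus of every member of $|L|$ has multiplier $m$ relative to $V$. Choose a point $v$ where $L$ separates $8$-jets, local coordinates $z$ at $v$, and a local trivialization of $L$. Write the equation of the hypersurface as $F=F_0+\cdots+F_8$, with $F_j$ homogeneous of degree $j$. Let $s_j$ be a section of $L$ with $8$-jet $F_j(z)$, and put $s(t)=\sum_j t^{8-j}s_j$. Substituting $z=t\zeta$ gives
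$$t^{-8}s(t)\equiv F(\zeta) \pmod t.$$
Thus $t^{-8}s(t)$ defines a divisor in the deformation of $V$ to the tangent space at $v$. Its general fiber over the $t$-line is a member of $|L|$. Its special fiber is $\{F=0\}$, which maps to the point $v$. Apply Lemma~\ref{lemm:spec} to the relative smooth locus.
\end{proof}

The next substitution is modeled on Mori's degeneration of hypersurfaces to double covers \cite{Mor}.

\begin{coro} \label{coro:bundle}
Keep the assumptions of Lemma~\ref{lemm:affine}. Let $G_1,\ldots,G_c$ be polynomials on $\bA^{n+1}$ of degree at most three, and $p_0,\ldots,p_c$ polynomials of degree at most two, with $p_0\neq 0$. Then every smooth $n$-dimensional open subscheme of
$$\{G_1=\cdots=G_c=0,\quad p_0+p_1u_1^2+\cdots+p_cu_c^2=0\}\subset \bA^{n+1}\times \bA^c$$
has multiplier $m$.
\end{coro}

\begin{proof}
Replace the equations $G_i=0$ by $G_i=tu_i$. By the Jacobian criterion, the resulting family is smooth over the $t$-line along the given open subscheme. For $t\neq 0$, the fiber is isomorphic to
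$$\{t^2p_0+p_1G_1^2+\cdots+p_cG_c^2=0\}\subset \bA^{n+1},$$
of degree at most $8$. Lemmas~\ref{lemm:spec} and \ref{lemm:affine} apply.
\end{proof}

\section{Pfister quadrics over products of elliptic curves}
\label{sect:pfister}

Fix $a\ge 5$ and $g\in \{a,a+1\}$, and set
$$b=2^{a-1}-1,\qquad k=g+1.$$
Note that $2k<b$.

\subsection{The base}
Choose algebraically independent complex numbers $e_0,e_0',e_1,\ldots,e_g$. Put $f(x)=(x-1)(x-e_0)(x-e_0')$, and consider the smooth projective curves
$$C:\ y_0^2=f(w^2),\qquad E_i:\ y_i^2=x_i(x_i-1)(x_i-e_i),\quad 1\le i\le g.$$
The curve $C$ has genus two and carries the involution $\sigma:w\mapsto -w$, with quotient
$$E_0:\ y_0^2=f(x_0),\qquad x_0=w^2.$$
Its Jacobian is isogenous to the product of $E_0$ and the Jacobian of $y^2=xf(x)$. These two curves and $E_1,\ldots,E_g$ have algebraically independent $j$-invariants. Set
$$A=E_1\times \cdots\times E_g,\qquad Z=A\times C,$$
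so that $\dim Z=k$, and
$$T=H^1(E_1,\bZ)\otimes \cdots\otimes H^1(E_g,\bZ)\otimes H^1(C,\bZ)\subset H^k(Z,\bZ).$$
Poincar\'e duality identifies $T\otimes T$ with $\End(T)$. Write $T_{\bQ}=T^+\oplus T^-$ for the decomposition into eigenspaces of $\sigma$. We use two properties:
\begin{itemize}
\item The Hodge group of $Z$ is $\mathrm{SL}_2^{g+2}$ \cite{Ima}. Its representations $T^+$ and $T^-$ are absolutely irreducible and non-isomorphic, and each occurs just once in $H^*(Z,\bQ)$.
\item The element $1+\sigma\in \End(T)$ is not divisible by any prime. For odd primes, this is because $2$ is an eigenvalue. For the prime $2$, note that $\sigma$ permutes the Weierstrass points of $C$ non-trivially, so acts non-trivially on $H^1(C,\bZ/2)$.
\end{itemize}

Let $\epsilon_i\in H^1(E_i,\bZ/2)$ classify the \'etale cover obtained by adjoining $\sqrt{x_i}$, and put $\alpha=\epsilon_1\cup\cdots\cup\epsilon_g$. The following argument is Gabber's \cite[Appendix]{CT}.

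\begin{lemm} \label{lemm:gabber}
For each non-zero $\gamma\in H^1(C,\bZ/2)$, the image of $\alpha\cup\gamma$ in $H^k(\bC(Z),\bZ/2)$ is non-zero.
\end{lemm}

\begin{proof}
The class $\gamma$ is non-zero in the function field of $C$. We add the elliptic curves one at a time. Let $Y$ be a variety over an algebraically closed subfield $F\subset \bC$, let $\beta\in H^*(F(Y),\bZ/2)$ be non-zero, and let $E$ be the curve $y^2=x(x-1)(x-e)$, with $e$ transcendental over $F$.

If $\beta\cup (x)$ vanishes over $\bC(Y\times E)$, then it vanishes over $F'(Y\times E)$ for a finite extension $F'$ of $F(e)$. Specialize at a place of $F'$ over $e=0$. The special fiber $y^2=x^2(x-1)$ is parametrized by $v=y/x$, with $x=v^2+1$. Hence $\beta\cup(v^2+1)=0$ over $F(Y)(v)$. Taking the residue at $v=\sqrt{-1}$ gives $\beta=0$, a contradiction.
\end{proof}

\subsection{The quadric bundles}
For $S\subset \{1,\ldots,a\}$, let $L_S$ be the line bundle on $A$ with trivialized square attached to $\sum_{i\in S}\epsilon_i$, and put $x_S=\prod_{i\in S}x_i$. The bundle $\bigoplus_SL_S$ carries a nondegenerate quadratic form. Where $x_1,\ldots,x_a$ are invertible, this is the Pfister form $\sum_Sx_Su_S^2$.

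Let $P\ra A$ be the associated smooth quadric bundle, of relative dimension $2b$. Let $R\subset P$ be the subbundle defined by the summands with $S=\emptyset$ or $a\in S$; it is smooth of relative dimension $b$. Put
$$\wP=P\times C,\qquad \wR=R\times C.$$
These are quadric bundles over $Z$.

An isotropic Pfister form is hyperbolic \cite[\S 6]{EKM}, so each of its subforms of more than half the rank is isotropic. Applying this over $\bC(P)$, we obtain a rational map over $A$
\begin{equation} \label{eq:psi}
\psi:P\dashrightarrow R.
\end{equation}

\begin{lemm}
The orthogonal bundles defining $P$ and $R$ are topologically trivial.
\end{lemm}

\begin{proof}
The bundle $L_{\{i\}}$ is the complexification of a real line bundle $\Lambda_i$, pulled back from the M\"obius bundle by a map $E_i\ra S^1$. The bundle $\Lambda_i\oplus\Lambda_i$ is trivial. With $\eta_i=[\Lambda_i]-1$, the class of $\bigotimes_{i=1}^c(\bR\oplus\Lambda_i)$ in $KO((S^1)^c)$ is therefore
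$$\prod_{i=1}^c(2+\eta_i)=2^c+\eta_1\cdots\eta_c.$$
The last term vanishes for $c\ge 3$, since $\eta_1\eta_2\eta_3$ is pulled back from $\widetilde{KO}(S^3)=0$. A stably trivial bundle whose rank exceeds the dimension of the base is trivial. Taking $c=a$ settles the case of $P$. Taking $c=a-1$ identifies the real bundle underlying $R$ with $\bR\oplus\Lambda_a^{\oplus 2^{a-1}}$, which is trivial.
\end{proof}

Write $Q_j$ for a smooth quadric of dimension $j$. We fix trivializations, so that
$$H^*(\wP,\bZ)=H^*(Z,\bZ)\otimes H^*(Q_{2b},\bZ),$$
$$H^*(\wR,\bZ)=H^*(Z,\bZ)\otimes H^*(Q_b,\bZ).$$
Let $h$ be the relative hyperplane class. The group $H^{2j}(Q_b,\bZ)$ is generated by $h^j$ when $2j<b$, and $h^b=2\,\mathrm{pt}$ on $Q_b$. Let $l_1,l_2$ be the classes of the two rulings of $Q_{2b}$. Then $l_1+l_2=h^b$, and we put $\lambda=l_1-l_2$.

The class $\lambda$ spans the kernel of multiplication by $h$ on $H^{2b}(P,\bQ)$. This has three consequences:
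\begin{itemize}
\item $\lambda$ is a Hodge class, so the decompositions above respect Hodge structures.
\item The reflection $\tau:u_{\emptyset}\mapsto -u_{\emptyset}$, which exchanges the rulings of each fiber, sends $\lambda$ to $-\lambda$.
\item $\lambda$ restricts to zero on $R$ and on $\{u_{\emptyset}=0\}$. Indeed, these are bundles of odd-dimensional quadrics, so their Gysin maps to $P$ are injective on rational cohomology, and their classes are positive powers of $h$.
\end{itemize}

\section{A degree formula}
\label{sect:degree}

Suppose that $\xi$ is a $k$-cycle on a projective variety mapping to $Z\times Z$. Let $\mu(\xi)\in T\otimes T$ be the K\"unneth component of the class of its pushforward. This is our substitute for the degree of a zero-cycle. The next lemma plays the part of Springer's theorem.

\begin{lemm} \label{lemm:even}
For every $k$-cycle $\xi$ on $Z\times \wR$ or on $\wR\times Z$, the class $\mu(\xi)$ is divisible by $2$.
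\end{lemm}

\begin{proof}
By symmetry, we treat $Z\times \wR$. We may assume that $\xi$ is the image of a smooth projective $k$-fold $W$. Write $p_1,p_2:W\ra Z$ for the projections. The operator $p_{1*}p_2^*$ commutes with the Hodge group. It therefore preserves $T$, where it equals
$$\mu(\xi)=1\otimes \phi,\qquad \phi\in \End(H^1(C,\bZ)).$$
Since $p_2$ lifts to $\wR$, the pullback of the Pfister form by $p_2$ is isotropic over $\bC(W)$. Hence it is hyperbolic, and its symbol $p_2^*(\epsilon_1\cup\cdots\cup\epsilon_a)$ vanishes in $H^a(\bC(W),\bZ/2)$ \cite[\S 16]{EKM}. Thus for each $\gamma\in H^1(C,\bZ/2)$, the class
$$\alpha\cup\phi(\gamma)=p_{1*}p_2^*(\alpha\cup\gamma)$$
is supported on a proper closed subset of $Z$. Lemma~\ref{lemm:gabber} gives $\phi\equiv 0 \pmod 2$.
\end{proof}

Let $\Gamma$ be a cycle of dimension $k+b$ on $\wR\times \wR$. Its class has K\"unneth components
$$\Gamma_0\otimes(1\times \mathrm{pt}),\qquad \Gamma_b\otimes(\mathrm{pt}\times 1),$$
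with $\Gamma_0,\Gamma_b\in T\otimes T=\End(T)$. Since $\Gamma^*$ commutes with the Hodge group,
$$\Gamma^*(y)=\Gamma_0(y),\qquad \Gamma^*(y\cdot \mathrm{pt})=\Gamma_b(y)\cdot \mathrm{pt},\qquad y\in T.$$

\begin{prop} \label{prop:degree}
We have $\Gamma_0\equiv \Gamma_b \pmod 2$.
\end{prop}

\begin{proof}
We may assume that $\Gamma$ is the image of a smooth projective variety $W$ of dimension $k+b$. Consider the virtual bundle $\theta=T_{Z\times Z}-T_W$ on $W$. We claim that
\begin{equation} \label{eq:claim}
\mu(c_b(\theta))\equiv 2\Gamma_b \pmod 4.
\end{equation}
Exchanging the factors then gives $\mu(c_b(\theta))\equiv 2\Gamma_0 \pmod 4$, and the proposition follows.

Let $\pi:W\ra Z\times \wR$ be the map obtained by projecting the first factor to $Z$. The cycle $\pi_*[W]$ has codimension $k$, and the $T\otimes T$-component of its class is $\Gamma_b\otimes 1$. The virtual normal bundle of $\pi$ is $\nu=\theta+T_{\wR/Z}$. In cohomology,
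$$c(T_{\wR/Z})^{-1}=(1+2h)(1+h)^{-b-2}=\sum_j\beta_jh^j,\qquad \beta_j\in \bZ.$$
Since $b+1$ is a power of two, this series is congruent to $(1+h)^{-1}$ modulo $(2,h^{b+1})$. So $\beta_b$ is odd. Setting $\xi_j=\pi_*c_j(\nu)\in \CH^{k+j}(Z\times\wR)$, we have
$$\mu(c_b(\theta))=\sum_{j=0}^b\beta_{b-j}\,\mu(h^{b-j}\xi_j).$$
The term with $j=0$ is $2\beta_b\Gamma_b$. We show that the others are divisible by $4$.

Suppose first that $j>k$. The Riemann--Roch formula for Steenrod operations on Chow groups says that $\xi_j$ represents $S^j(\pi_*[W])$ in $\CH^{k+j}/2$. The operation $S^j$ vanishes on classes of codimension less than $j$. For both facts see \cite{Bro} or \cite[\S 61]{EKM}. Hence $\xi_j$ is twice an algebraic class, and Lemma~\ref{lemm:even} shows that $4$ divides $\mu(h^{b-j}\xi_j)$.

Now suppose that $1\le j\le k$. Then $2j<b$, so the $T\otimes T$-component of the class of $\xi_j$ is $\delta\otimes h^j$, with $\delta\in T\otimes T$. Thus $\mu(h^{b-j}\xi_j)=2\delta$. By the topological Riemann--Roch formula, the class of $\xi_j$ reduces modulo $2$ to $\Sq^{2j}(\pi_*[W])$. Steenrod squares of positive degree vanish on $Z\times Z$, which is a product of orientable surfaces. The Cartan formula therefore gives
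$$\delta\otimes h^j\equiv \Gamma_b\otimes \Sq^{2j}(1)=0 \pmod 2.$$
So $\delta$ is even, which proves (\ref{eq:claim}).
\end{proof}

\section{A bundle of affine quadrics}
\label{sect:model}

To reach every dimension, we add one more factor to the base. Fix $s\ge 0$. If $s=0$, let $M$ be a point and $K=\bQ$. If $s>0$, let $M\subset \bP^{3s+1}$ be a complete intersection of $s+1$ cubics, very general with respect to the curves already chosen, and put $K=H^{2s}(M,\bQ)_{\prim}$.

In the latter case $\omega_M=\cO_M(1)$, so $K^{2s,0}\neq 0$. The Zariski closure of the monodromy group contains $\mathrm{SO}(K)$ \cite{Bea}, so the Hodge group of $Z\times M$ is $\mathrm{SL}_2^{g+2}\times \mathrm{SO}(K)$. Thus for all $s$, the representations $T^{\pm}\otimes K$ are absolutely irreducible and non-isomorphic. Each occurs once in $H^*(Z\times M,\bQ)$ and has non-zero $(k+2s,0)$-part.

\begin{lemm} \label{lemm:planes}
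For $s>0$, there is a smooth complete intersection $M_0$ of the same type as $M$, with algebraic classes $\kappa,\kappa'\in H^{2s}(M_0,\bZ)$ such that $\kappa$ is primitive and $\kappa\cdot\kappa'$ is odd.
\end{lemm}

\begin{proof}
Take $s+1$ general cubics containing two disjoint $s$-planes $\Pi_1,\Pi_2$. Their intersection $M_0$ is smooth away from the planes, by Bertini's theorem. Along $\Pi_i$, their differentials are $s+1$ general sections of a globally generated bundle of rank $2s+1$. These are dependent only in codimension $s+1$, hence nowhere. So $M_0$ is smooth.

The normal bundle of $\Pi_1$ in $M_0$ has total Chern class
$$(1+t)^{2s+1}(1+3t)^{-s-1}\equiv (1+t)^s \pmod 2,$$
where $t$ is the hyperplane class. Thus $\Pi_1^2$ is odd. Take $\kappa=\Pi_1-\Pi_2$ and $\kappa'=\Pi_1$.
\end{proof}

Let $Z^{\circ}\subset E_0\times A\times M$ be the open subset of the product of the standard affine charts on which $x_0x_1\cdots x_a\neq 0$. Define
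\begin{equation} \label{eq:U}
U=\Big\{x_0+\sum_{S\neq\emptyset}x_Su_S^2=0\Big\}\subset Z^{\circ}\times \bA^{2^a-1}.
\end{equation}
It is smooth of dimension $n=k+2s+2b$.

\begin{theo} \label{theo:model}
If $U$ has multiplier $m$, then $m$ is even.
\end{theo}

\begin{proof}
Let $N$ be a vertical cycle satisfying (\ref{eq:mult}). Put $Y=P\times C\times M$, with the involution $\iota=\tau\times\sigma\times 1$. Let $\wU\subset Y$ be the open subset lying over $Z^{\circ}$ on which $u_{\emptyset}\neq 0$. The functions $wu_S/u_{\emptyset}$ define an \'etale double cover $\wU\ra U$ with covering involution $\iota$. Let $\wN$ be the closure in $Y\times Y$ of the pullback of $N$. It is vertical, and
$$\wN^*=\iota^*\wN^*=\wN^*\iota^*.$$

\smallskip
\noindent\emph{Step 1: The action of $\wN$.}
The operator $\wN^*$ commutes with the Hodge group. So it preserves each $T^{\pm}\otimes K\otimes H^{2j}(Q_{2b},\bQ)$ and acts through the last factor. Its image is supported on a divisor, hence contains no non-zero class of type $(p,0)$. Therefore
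\begin{equation} \label{eq:zero}
\wN^*=0 \quad\text{on } T_{\bQ}\otimes K\otimes 1.
\end{equation}
In the middle degree, $\iota^*=-1$ on $T^+\otimes K\otimes\lambda$ and on $T^-\otimes K\otimes h^b$, so $\wN^*$ kills these. On the remaining summands
$$T^+\otimes K\otimes h^b,\qquad T^-\otimes K\otimes\lambda,$$
it acts by rational scalars, which we call $2m^+$ and $2m^-$.

We claim that $m^-=m$. The complement $Y\setminus\wU$ is the union of $\{u_{\emptyset}=0\}$ and the preimages of finitely many divisors $D\subset Z\times M$. The class $\lambda$ vanishes on $\{u_{\emptyset}=0\}$. The Hodge structure $T^-\otimes K$ maps to zero on a resolution of each $D$, since it is simple and has a non-zero $(k+2s,0)$-part. Thus the classes in $T^-\otimes K\otimes\lambda$ vanish on a resolution of $Y\setminus\wU$. By \cite[Prop.~8.2.7]{Del3}, they vanish on $Y\setminus\wU$ itself, so they are Poincar\'e dual to compact cycles in $\wU$. For two such classes $v,v'$, equation (\ref{eq:mult}) gives
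$$\langle \wN^*v,v'\rangle=m\langle v+\iota^*v,v'\rangle=2m\langle v,v'\rangle.$$
The pairing is nondegenerate on $T^-\otimes K\otimes\lambda$, and the claim follows.

For $y\in T$ write $y^{\pm}=\frac12(1\pm\sigma)y$. Since $l_1,l_2=\frac12(h^b\pm\lambda)$, we find for $z\in K$ that
\begin{equation} \label{eq:middle}
\begin{aligned}
\wN^*(y\,z\,l_1)&=m^+y^+z\,h^b+m\,y^-z\,\lambda,\\
\wN^*(y\,z\,l_2)&=m^+y^+z\,h^b-m\,y^-z\,\lambda.
\end{aligned}
\end{equation}

\smallskip
\noindent\emph{Step 2: The number $m^+$ is an integer congruent to $m$ modulo $2$.}
Take $z$ integral and indivisible in (\ref{eq:middle}). The left side is an integral class. Reading off the coefficient of $l_1$ gives $m^+y^++my^-\in T$. Subtracting $my$, we see that
$$\frac{m^+-m}{2}\,(1+\sigma)\in \End(T).$$
No prime divides $1+\sigma$, so $m^+-m\in 2\bZ$.

\smallskip
\noindent\emph{Step 3: Removing $M$.}
We construct a cycle $N'$ of dimension $k+2b$ on $\wP\times\wP$ and an odd integer $q$ such that, for $y\in T$,
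\begin{equation} \label{eq:Nprime}
N'^*(y)=0,\qquad N'^*(y\,l_i)=q\,(m^+y^+h^b\pm m\,y^-\lambda).
\end{equation}
If $s=0$, take $N'=\wN$. Otherwise, as $M$ is very general, $\wN$ spreads out over a variety dominating the parameter space of $M$, with $\wP$ fixed. Specialize it to a cycle $\wN_0$ on $(\wP\times M_0)^2$. The class of $\wN_0$ is obtained from that of $\wN$ by parallel transport, so (\ref{eq:zero}) and (\ref{eq:middle}) remain valid. Now intersect $\wN_0$ with $\kappa'$ on the first copy of $M_0$ and with $\kappa$ on the second, and push forward to $\wP\times\wP$. This gives (\ref{eq:Nprime}), with $q=\kappa\cdot\kappa'$.

\smallskip
\noindent\emph{Step 4: Applying the degree formula.}
Let $i:\wR\ra\wP$ be the inclusion. Recall that
$$i^*\lambda=0,\qquad i^*h^b=2\,\mathrm{pt},\qquad i^*l_1=i^*l_2=\mathrm{pt}.$$
Let $\Theta\subset\wP\times_Z\wR$ be the closure of the graph of the map induced by (\ref{eq:psi}). The operator $\Theta^*$ is linear over $H^*(Z,\bZ)$ and commutes with the Hodge group. Hence there are integers $\rho_1,\rho_2$ with
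$$\Theta^*(y)=y,\qquad \Theta^*(y\cdot\mathrm{pt})=y\,(\rho_1l_1+\rho_2l_2),\qquad y\in T.$$

The correspondence $\Gamma$ on $\wR\times\wR$ acting by $i^*\Theta^*$ has $\Gamma_0=1$ and $\Gamma_b=\rho_1+\rho_2$. By Proposition~\ref{prop:degree}, $\rho_1+\rho_2$ is odd. By (\ref{eq:Nprime}), the correspondence $\Gamma'$ acting by $i^*N'^*\Theta^*$ has
$$\Gamma'_0=0,\qquad \Gamma'_b=q\,(\rho_1+\rho_2)\,m^+(1+\sigma).$$
Since $1+\sigma\not\equiv 0\pmod 2$, Proposition~\ref{prop:degree} shows that $m^+$ is even. By Step 2, so is $m$.
\end{proof}

\section{Hypersurface sections}
\label{sect:sections}

We prove Theorem~\ref{theo:parity}. Let $B\subset |L|$ parametrize the smooth members.

\subsection{Monodromy}
We have
$$H^n(X,\bQ)=H^n(V,\bQ)\oplus H^n(X,\bQ)_{\van}.$$
The group $\pi_1(B)$ acts trivially on the first summand and absolutely irreducibly on the second. By \cite[\S 4.4]{DelW}, its image is Zariski dense in the symplectic group when $n$ is odd. When $n$ is even, it is either finite or Zariski dense in the orthogonal group.

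In the finite case, the intersection form on the vanishing cohomology would be definite. To exclude this, use the degeneration of Lemma~\ref{lemm:affine} with $F=1+\sum\zeta_i^8$. Compact $n$-cycles on $\{F=0\}$ move to smooth members of $|L|$, keeping their intersection numbers, and have zero image in $H_n(V,\bQ)$. These cycles span the primitive homology of the Fermat octic, on which the form is indefinite by the Hodge--Riemann relations.

Thus every subgroup of finite index in $\pi_1(B)$ acts absolutely irreducibly and non-trivially on the vanishing cohomology.

Let $N$ be a vertical cycle on $X\times X$. As $X$ is very general, $N$ belongs to a family whose base $S$ dominates $B$. The image of $\pi_1(S)$ in $\pi_1(B)$ has finite index and commutes with $N^*$. So $N^*$ preserves the vanishing cohomology and acts on it by a rational scalar $m$. This is an integer, being an eigenvalue of an integral operator, and it is constant on $S$. The vanishing cohomology is Poincar\'e dual to the kernel of $H_n(X,\bQ)\ra H_n(V,\bQ)$. Hence the general member of $|L|$ has multiplier $m$ relative to $V$.

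\subsection{Equations for $U$}
By Theorem~\ref{theo:model}, it remains to put an $n$-dimensional variety (\ref{eq:U}) in the form required by Corollary~\ref{coro:bundle}. Since $n\ge 36$, there is an $a\ge 5$ with
$$n=2^a+a-1+j,\qquad 0\le j\le 2^a.$$
Write $j=2s+e$ with $e\in\{0,1\}$, and put $g=a+e$. Then $k+2s+2b=n$.

Split $\{1,\ldots,a\}$ into two parts, of sizes $a_1=\lfloor a/2\rfloor$ and $a_2=\lceil a/2\rceil$. We embed the affine chart of $E_0\times A\times M$ as a smooth complete intersection in affine space, using:
\begin{itemize}
\item the coordinates $x_i,y_i$ for $0\le i\le g$, with $g+1$ cubic equations;
\item if $s>0$, the $3s+1$ coordinates of $M$, with $s+1$ cubic equations;
\item a coordinate $x_S$ for each subset $S$ of one of the two parts with $|S|\ge 2$, with an equation $x_S=x_ix_{S\setminus\{i\}}$ for some $i\in S$.
\end{itemize}
The last item contributes $2^{a_1}+2^{a_2}-a-2$ equations. The total number of equations is therefore at most
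$$s+e+2^{a_1}+2^{a_2}\le 2^{a-1}+2^{a_1}+2^{a_2}\le 2^a-1.$$
Add further coordinates, each set equal to zero, until there are exactly $c=2^a-1$ equations. The ambient affine space then has dimension
$$(k+2s)+(2^a-1)=n+1.$$
All equations have degree at most three. Every coefficient $x_S$ in (\ref{eq:U}) is a product of at most two coordinates, and $x_0$ is a coordinate. By Corollary~\ref{coro:bundle}, $U$ has multiplier $m$. So $m$ is even, and Theorem~\ref{theo:parity} is proved. \qed

\section{Complete intersections}
\label{sect:ci}

We prove Theorem~\ref{theo:ci}. Let $B$ now parametrize smooth complete intersections of the given dimension and multidegree. The members for which the conclusion of Theorem~\ref{theo:parity} fails form a countable union of constructible subsets of $B$. None of these is dense, by Theorem~\ref{theo:parity} applied to $L=\cO_V(d_r)$, with $V$ a general complete intersection of multidegree $(d_1,\ldots,d_{r-1})$. So the conclusion of Theorem~\ref{theo:main} holds for very general $X$ in $B$.

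Let $X'$ be a member of $B$ stably birational to $X$. The Hodge structure $H^n(X,\bQ)_{\prim}$ is simple of rank greater than one and embeds in $H^n(X',\bQ)$. Comparing ranks gives an isomorphism of Hodge structures
\begin{equation} \label{eq:iso}
H^n(X,\bQ)_{\prim}\simeq H^n(X',\bQ)_{\prim}.
\end{equation}
The left side has only scalar endomorphisms, so (\ref{eq:iso}) multiplies the polarization by a positive number. We show that only finitely many $X'$ admit such an isomorphism.

Let $H$ be the primitive lattice, $G$ the isometry group of $H_{\bR}$, and $\Sigma\subset G$ the monodromy group. Let $\cD$ be the period domain, and $\cP\subset\cD$ the closure of the image of the universal cover of $B$. We use the following facts:
\begin{itemize}
\item $\Sigma$ has finite index in the isometry group of $H$ \cite{Bea}, so it is a lattice in $G$.
\item $\cP$ is an irreducible analytic subset, of the same dimension as the period image \cite[\S 9]{Gri}. The Hodge structures in question have level at least three, so Griffiths transversality prevents $\cP$ from being a component of $\cD$.
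\item Pairs of points of $B$, together with an isomorphism as in (\ref{eq:iso}), are parametrized by countably many algebraic varieties over $B\times B$. The fibers of $B\ra\Sigma\backslash\cD$ are algebraic. Both statements follow from \cite{CDK}.
\item The infinitesimal Torelli theorem holds for these complete intersections \cite{Fle}. Thus each fiber of $B\ra\Sigma\backslash\cD$ contains finitely many isomorphism classes.
\end{itemize}

Let $\Sigma'\subset G$ be the stabilizer of $\cP$, a closed subgroup containing $\Sigma$. Its Lie algebra is stable under $\Sigma$, so it is an ideal in the simple Lie algebra of $G$. It is not the whole algebra, as $\cP$ is not a component of $\cD$. Hence $\Sigma'$ is discrete, and the lattice $\Sigma$ has finite index in it.

After choosing markings and rescaling, (\ref{eq:iso}) gives an element $\gamma\in G$ carrying the period point of $X$ in $\cP$ to that of $X'$. Since $X$ is very general, this isomorphism belongs to an irreducible family dominating the first factor of $B\times B$. So $\gamma$ maps a non-empty open subset of $\cP$ into $\cP$. By irreducibility, $\gamma\in\Sigma'$.

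The period point of $X'$ therefore takes at most $[\Sigma':\Sigma]$ values in $\Sigma\backslash\cD$. This leaves finitely many possibilities for $X'$. \qed

\end{document}
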